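# The compressible Euler limit of the Boltzmann equation with an order-one Prandtl layer, uniformly in the accommodation coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the compressible Euler limit of the hard-sphere Boltzmann equation in a half-space with Maxwell reflection. The wall temperature and tangential velocity may differ from those of the Euler flow by any amount, and the result is uniform in the accommodation coefficient $\alpha\in[0,1]$. The data are assumed analytic near the wall. We also derive the nonlinear compressible Prandtl system for the boundary layer.

## 1. Introduction

Write $x=(y,x_3)\in\mathbb R^2\times\mathbb R_+$ and $v=(\bar v,v_3)$. We describe a fluid state by $W=(w,p,q)$, where $w=(u_1,u_2,T)$, $p=\rho T$ and $q=u_3$. Its Maxwellian is $M(W)=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$. With $Q$ the symmetrized hard-sphere operator, we study
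$$\mathcal P(F):=\varepsilon(\partial_t+v\cdot\nabla_x)F-Q(F,F)=0,\qquad \mathcal B_{w^b}F=0\ \text{ at }x_3=0. \tag{1.1}$$
Here $w^b=(\bar u^b,T^b)(t,y)$ is the state of the wall and, for $v_3>0$,
$$\mathcal B_wF=F(v)-(1-\alpha)F(\bar v,-v_3)-\alpha\mathcal M_w(v)\int_{v_3'<0}|v_3'|F\,dv',\qquad \mathcal M_w=\frac{e^{-|v-(\bar u,0)|^2/2T}}{2\pi T^2}.$$
This is the mass-conserving normalization. Solutions are understood along almost every characteristic.

### Previous results

Without a boundary, the limit is due to Nishida [Ni] and Caflisch [Ca]; see also [GJJ]. The best half-space results known to me are these.

- Guo, Huang and Wang [GHW] treat $\alpha=0$.
- Jiang, Luo and Tang [JLT1] treat $\alpha=\sqrt{2\pi\varepsilon}$. They require the wall Maxwellian to equal the trace of the Euler Maxwellian, and $\rho\sqrt T$ to be small.
- The same authors [JLT2] treat $\alpha=1$, again for a wall that matches the Euler trace.
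- Jiang and Wu [JW1] prove the acoustic limit for fixed $\alpha\in(0,1]$. In [JW2] they formally derive slip conditions for $\alpha\sim\varepsilon^\beta$.

The layers in these theorems are weak and linear. A general wall creates a nonlinear layer of order one, a case left open in [JLT1] and [JW1]. Strong layers have been handled in the *incompressible* scaling: by Jang and Kim [JK] for diffuse reflection, and in [KN, JWWZ] for shear flows. For Navier–Stokes analogues with analytic data, see [SC, KVW, WWZ].

### The result

We make two assumptions.

**(H1)** $W^E\in C_b^\infty([0,t_E]\times\overline{\mathbb R^3_+})$ solves the Euler equations of a monatomic gas, with $q^E=0$ at the wall and $p^E,T^E$ bounded below by a positive constant.

**(H2)** For some $r_0>0$, the restriction of $W^E(0,\cdot)$ to $x_3<r_0$ has a bounded holomorphic extension to $\{|\operatorname{Im}y|,|x_3|<r_0\}$. The wall state $w^b$ has one to $\{|t|,|\operatorname{Im}y|<r_0\}$, and $\inf T^b>0$.

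For example, any uniformly analytic datum with $p,T$ bounded below, $(w,p)$ even in $x_3$ and $q$ odd gives such a flow. No relation between $w^b$ and $W^E$ is assumed.

Fix $a>0$ with $4a\max(\sup T^E,\sup T^b)<1$. Put $\|f\|_X=\operatorname{ess\,sup}_v e^{a|v|^2}|f|$ and
$$A=\sqrt\varepsilon+\min(1,\alpha/\sqrt\varepsilon).$$
In the matched case $w^b=w^E|_{x_3=0}$, put $A=\sqrt\varepsilon$ instead.

**Theorem.** Under (H1)–(H2) there are $\bar t,\varepsilon_0,C>0$ with the following properties.

**(a)** For every $\varepsilon\in(0,\varepsilon_0)$ and every $\alpha\in[0,1]$, problem (1.1) has a solution $F\ge0$ on $[0,\bar t]$ with
$$\|F-M(W^E)\|_X\le CA\Big(\frac{\sqrt\varepsilon}{\sqrt\varepsilon+x_3}+\sqrt\varepsilon\Big). \tag{1.2}$$

**(b)** Let $\varepsilon\to0$ and $\alpha/\sqrt\varepsilon\to\bar\alpha\in[0,\infty]$, and put $P=p^E|_{x_3=0}$. Along a subsequence, $F(t,y,\sqrt\varepsilon\zeta)\to M(\bar u,T,P,0)$ in $X$, locally uniformly for $\zeta\ge0$. With $\rho=P/T$ and $D_t=\partial_t+\bar u\cdot\nabla_y+\mathsf q\partial_\zeta$, the limit solves
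$$\begin{gathered}\partial_t\rho+\nabla_y\cdot(\rho\bar u)+\partial_\zeta(\rho\mathsf q)=0,\qquad \rho D_t\bar u+\nabla_yP=\partial_\zeta(\mu\partial_\zeta\bar u),\\ \tfrac52\rho D_tT-D_tP=\partial_\zeta(\kappa\partial_\zeta T)+\mu|\partial_\zeta\bar u|^2,\end{gathered}\tag{1.3}$$
where $\mu(T)$ and $\kappa(T)$ are the Chapman–Enskog coefficients. As $\zeta\to\infty$, $(\bar u,T)\to w^E|_{x_3=0}$. At $\zeta=0$ we have $\mathsf q=0$ and
$$\mu\partial_\zeta\bar u=\frac{\bar\alpha P}{\sqrt{2\pi T}}(\bar u-\bar u^b),\qquad \kappa\partial_\zeta T=\frac{\bar\alpha P}{\sqrt{2\pi T}}\Big(2(T-T^b)-\tfrac12|\bar u-\bar u^b|^2\Big). \tag{1.4}$$
For $\bar\alpha=\infty$, (1.4) means $(\bar u,T)=w^b$.

The theorem removes the matching condition and covers all $\alpha$ at once, for three-dimensional flows of any amplitude and any temperature ratio. If $\alpha=o(\sqrt\varepsilon)$, the convergence is uniform up to the wall. If $\bar\alpha>0$ and the wall is unmatched, (1.4) forces a layer of order one.

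As in the earlier works, the initial data are well prepared: they are constructed in the proof and contain the layers. The time $\bar t$ may be smaller than $t_E$. The weak-layer theorems above need only Sobolev regularity, and [JLT1] allows cutoff hard potentials. We do not recover those features.

### Method

Near the wall we construct a function that solves (1.1) up to $O(e^{-c/\varepsilon})$. For short times this beats the crude growth bound $e^{Ct/\varepsilon}$, so no stability property of the layer is needed. The construction is a single iteration in an algebra of exponential sums (§§2–4). We then glue this function to an interior solution (§§5–6).

Several tools are borrowed:

- the generalized kernel and penalization for half-line problems [BCN, CGS, UYY];
- the splitting that changes velocity weights [Ca, GMM];
- the $L^2$–$L^\infty$ method [GJJ];
- Nagumo's norms, the Lyusternik–Graves iteration, and a linearized Dorodnitsyn–Howarth substitution.

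All constants are independent of $\varepsilon$ and $\alpha$.

## 2. The steady half-line problem

Fix a compact convex set $\mathcal K\subset\{p>0,\ 0<T<1/(4a)\}$ whose interior contains the closures of the ranges of $W^E$ and $(w^b,p^E,0)$. Let $X_{a'}$ be the space $X$ with $a'$ in place of $a$. Put $Y_{a'}=\langle v\rangle X_{a'}$ and $Y=Y_a$. Let $\mathsf mf=\int(1,v,|v|^2/2)f\,dv$, and let $X^0,Y^0$ be its kernels in $X,Y$. By conservation of energy, $Q:X\times X\to Y^0$ is bounded.

We use the following classical facts about $L=L_W=-2Q(M(W),\cdot)=\nu-K$ [CIP, Ch. 7]. One has $\nu\sim\langle v\rangle$. The operator $L$ is symmetric for $\langle f,g\rangle=\int fg/M$. Its kernel is spanned by the $W$-derivatives of $M$, and on the orthogonal complement $\langle Lf,f\rangle\ge c\langle\nu f,f\rangle$.

For $\varpi=e^{a'|v-u'|^2}$ with $0<a'<1/(2T)$, the gain and loss parts of $K$ satisfy
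$$|K(v,v')|\frac{\varpi(v)}{\varpi(v')}\le\mathsf k(v-v'),\qquad \mathsf k(v)=C|v|^{-1}e^{-c|v|^2}, \tag{2.1}$$
locally uniformly in $(W,a',u')$. Indeed, put $r=|v-v'|$ and $r'=(|v-u|^2-|v'-u|^2)/r$. The exponent in the explicit weighted gain kernel is then $-(r^2+r'^2)/8T+(a'-1/4T)rr'+O(r)$, whose quadratic part is negative definite.

The kernel is continuous off the diagonal, so (2.1) makes $\nu^{-1}K$ compact on $X_{a'}$. The null space of $L$ does not depend on $a'$, because $Lf=0$ reads $(\nu-1_{|v|>r}K)f=1_{|v|\le r}Kf$, and the left side is invertible for large $r$. Hence $L:X^0\to Y^0$ is an isomorphism, and likewise for every $a'\in(0,1/2T)$. Its inverse is holomorphic in $W$ near real states.

Now let $V=(w,p,0)\in\mathcal V:=\mathcal K\cap\{q=0\}$. Let $\mathsf e_1,\dots,\mathsf e_5$ be the derivatives of $M$ at $V$ with respect to $(w,p,q)$. For $i\le3$ we have $v_3\mathsf e_i\in Y^0$, and we put $\mathsf a_i=L^{-1}(v_3\mathsf e_i)$. Expressions such as $w\cdot\mathsf e$ and $g\cdot\mathsf a$ are sums over $i\le3$.

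Let $E$ be the span of these eight functions, and let $[f,g]=\langle v_3f,g\rangle$. By parity and the definitions, the only nonzero pairings among them are
$$[\mathsf e_i,\mathsf a_i]=k_i>0\quad(i\le3),\qquad[\mathsf e_4,\mathsf e_5]>0.$$
So $[\cdot,\cdot]$ is nondegenerate on $E$. Let $\Pi$ be the $[\cdot,\cdot]$-orthogonal projection onto $E$. Let $\Pi'$ be the projection onto $v_3E$ along $E^\perp$. Since $LE\subset v_3E$,
$$\Pi'v_3=v_3\Pi,\qquad\Pi'L=L\Pi,\qquad\Pi'Y^0\subset v_3\operatorname{span}(\mathsf e_1,\mathsf e_2,\mathsf e_3).$$

Define $\tilde Lf=Lf+\sum_\psi v_3\psi[\psi,f]=:\nu f-\tilde Kf$, summing over the eight basis functions. Nondegeneracy gives $\langle\tilde Lf,f\rangle\ge c\langle\nu f,f\rangle$. Each $\psi$ lies in all the spaces $X_{a'}$ with $a'<1/2T$, so $\tilde K$ also satisfies (2.1).

Write $\mathcal B=\mathcal B_w$. Its diffuse part is the orthogonal projection onto $M$ in $L^2(|v_3|dv/M)$. Hence, for real $f$,
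$$\mathcal Bf=0\ \Longrightarrow\ [f,f]\le0. \tag{2.2}$$
If $\alpha>0$, equality holds only for $f\in\mathbb RM$.

**Lemma 1.** The map $\mathsf Tf=(v_3\partial_\xi f+\tilde Lf,\ \mathcal Bf(0))$ is an isomorphism from $\{f\in L^\infty(\mathbb R_+;X):v_3\partial_\xi f\in L^\infty(\mathbb R_+;Y)\}$ onto $L^\infty(\mathbb R_+;Y)\times X|_{v_3>0}$. The same holds for every weight $a'\in(0,1/2T)$.

*Proof.* First let $a'>1/4T$, so that $Y_{a'}\subset L^2(dv/M)$. Replace $\tilde K$ by $\theta\tilde K$ with $\theta\in[0,1]$. For $\theta=0$ the inverse is explicit: integrate from infinity for $v_3<0$, and then from the wall for $v_3>0$.

By the method of continuity, it suffices to prove an a priori bound uniform in $\theta$. Subtracting a solution of the $\theta=0$ problem, we may assume the data are $(s,0)$. Then $\|f\|\le C(\|s\|+\|\tilde Kf\|_{L^\infty Y})$.

The energy identity with weight $e^{-c|\xi-\xi_0|}$, together with coercivity and (2.2), bounds the $L^2$ norm of $f$ on every unit $\xi$-interval by $C\|s\|$.

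By (2.1), velocities with $|v'|>r$ or $|v_3'|<1/r$ contribute $o(1)\|f\|$ to $\|\tilde Kf\|_{L^\infty Y}$ as $r\to\infty$. For the other velocities, the equation gives $|\partial_\xi f|\le C_r(\|f\|+\|s\|)$. Replace $f$ there by its average over $[\xi,\xi+\iota]$ and use $\mathsf k\in L^2$. This gives
$$\|\tilde Kf\|_{L^\infty Y}\le(o(1)+C_r\iota)(\|f\|+\|s\|)+C_r\iota^{-1/2}\|s\|.$$
Take $r$ large and then $\iota$ small to obtain the bound.

For a smaller weight, write $\mathsf T=\mathsf T_r-\mathsf K_r$ with $\mathsf K_rf=(1_{|v|\le r}\tilde Kf,0)$. For large $r$, $\mathsf T_r$ is invertible for both weights, and $\mathsf K_r$ maps into the space already treated. So $\mathsf T_r^{-1}+\mathsf T^{-1}\mathsf K_r\mathsf T_r^{-1}$ is a right inverse. A null vector satisfies $f=\mathsf T_r^{-1}\mathsf K_rf$, so it lies in the space already treated and vanishes. ∎

Let $X^b$ consist of the $b\in X|_{v_3>0}$ with $\int_{v_3>0}v_3b\,dv=0$.

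**Lemma 2.** There are a complex neighbourhood $\mathcal V_{\mathbb C}$ of $\mathcal V$ and constants $\sigma,c,C>0$ such that the following holds for $V\in\mathcal V_{\mathbb C}$, with holomorphic dependence on $V$.

(i) Let $b\in X^b$. Let $s$ be $Y$-valued and holomorphic in a sector $|\arg\xi|<\sigma'\le\sigma$, and $O(e^{c|\xi|/2})$ on closed subsectors. There are $w^\circ,g^\circ\in\mathbb C^3$ and a holomorphic $h^\circ$, linear in $(s,b)$, with
$$\Pi h^\circ=0,\qquad (v_3\partial_\xi+L)h^\circ=(1-\Pi')s,\qquad\mathcal B(w^\circ\cdot\mathsf e+g^\circ\cdot\mathsf a+h^\circ(0))=b.$$
On each ray,
$$\|h^\circ(\xi)\|_X+e^{-c|\xi|}|(w^\circ,g^\circ)|\le Ce^{-c|\xi|}\|b\|+C\sup_{\xi'}e^{-c|\xi-\xi'|}\|s(\xi')\|_Y.$$

(ii) For $i\le3$ there are numbers $\gamma_i$, with $c\le|\gamma_i|\le C$ and $|\arg\gamma_i|\le1/10$, and holomorphic functions $h_i$, with $\|h_i(\xi)\|_X\le C\alpha e^{-c|\xi|}$, such that
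$$\Pi h_i=0,\qquad(v_3\partial_\xi+L)h_i=0,\qquad\mathcal B(\mathsf e_i-\alpha\gamma_i\mathsf a_i+h_i(0))=0.$$

*Proof.* The operator $\mathsf T$ is norm continuous in $(V,\alpha)$ and holomorphic in $V$. By compactness, its inverse is uniformly bounded, and remains so under three small perturbations:

- making $V$ complex;
- multiplying $\tilde L$ by a complex number $\omega$ near $1$;
- conjugating by $e^{-c|\xi-\xi_0|}$.

The last one gives the pointwise bounds.

Let $f_\omega(r)$ solve $v_3\partial_rf+\omega\tilde Lf=\omega s(\omega r)$ with $\mathcal Bf(0)=b$. It is holomorphic in $\omega$. Uniqueness gives $f_{\omega\omega'}(r)=f_\omega(\omega'r)$ for real $\omega'$ near $1$. Hence $f(\omega r)=f_\omega(r)$ defines a holomorphic solution whose trace $f(0)$ is the same on all rays.

Put $h^\circ=(1-\Pi)f$. Applying $1-\Pi'$ removes the penalty and gives the equation for $h^\circ$. The $\mathsf e_5$-coefficient of $\Pi f(0)$ vanishes, because $\int v_3f(0)=\int_{v_3>0}v_3b=0$. Also $\mathcal B\mathsf e_4=0$. This proves (i).

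For (ii), first take $V$ real. We have $\mathcal B\mathsf e_i=\alpha\mathsf e_i^\perp$, where $\mathsf e_i^\perp\neq0$ is the part of $\mathsf e_i$ orthogonal to $M$ in $L^2(v_3>0;v_3dv/M)$. Put
$$f^1=\mathsf T^{-1}(0,-\mathsf e_i^\perp),\qquad f=\alpha f^1,\qquad h=(1-\Pi)f.$$
The reflection symmetries in $v_1-u_1$ and $v_2-u_2$ give
$$\varphi:=\mathsf e_i+f(0)=\mathsf A\mathsf e_i+\mathsf B\mathsf a_i+\mathsf C\mathsf e_4+h(0),\qquad\mathcal B\varphi=0.$$
By (2.2) and the energy identity for $h$,
$$0\ge[\varphi,\varphi]=2k_i\mathsf A\mathsf B+2\int_0^\infty\langle Lh,h\rangle\,d\xi.$$
So $\mathsf A\mathsf B\le0$. Suppose $\alpha>0$ and $\mathsf A\mathsf B=0$. Then $\varphi\in\mathbb RM$, so $f(0)$ is nonzero and even in $v_3$. But then $2\int\langle\tilde Lf,f\rangle=[f(0),f(0)]=0$, a contradiction.

At $\alpha=0$ we have $\mathsf A=1$, and $\mathsf B/\alpha=[f^1(0),\mathsf e_i]/k_i$ extends continuously with value $-\|\mathsf e_i^\perp\|^2/k_i$. Thus $\mathsf A$ never vanishes, and $\gamma_i=-\mathsf B/(\alpha\mathsf A)$ is continuous and positive on $\mathcal V\times[0,1]$. Set $h_i=h/\mathsf A$ and shrink $\mathcal V_{\mathbb C}$. All identities extend to complex $V$ by analyticity. ∎

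## 3. An algebra of exponential sums

The Cauchy–Kovalevskaya theorem gives a bounded holomorphic Euler solution on $\{|t|,|\operatorname{Im}y|,|x_3|<r_1\}$ with datum $W^E(0)$. It has the same time derivatives as $W^E$ at $t=0$, so its normal velocity vanishes on $x_3=0$. By local uniqueness it equals $W^E$ for small $t,x_3\ge0$. We denote it by $W^E$ as well, and shrink $r_1$ when needed.

Let $\eta>0$ be small and let $\varepsilon\le\eta^4$. **Until $\eta$ is fixed at the end of §4, constants are also independent of $\eta$.** Put
$$t=\eta(\tau-3),\quad x_3=\eta z,\quad\delta^2=\varepsilon/\eta,\quad\Lambda=\eta^{-1/2},\quad\ell=\Lambda\delta.$$
Then $z/\ell=x_3/\sqrt\varepsilon$ and
$$\mathcal P(F)=\delta^2(\partial_\tau+\eta\bar v\cdot\nabla_y+v_3\partial_z)F-Q(F,F).$$
Define
$$W^0=W^E+1_{\alpha>\sqrt\varepsilon}\,e^{-z/\ell}\,(w^b-w^E|_{x_3=0},0,0).$$
Let $W_*(y,z)=(w_*(y,z),p_*(y),0)$ be the same expression with $W^E$ and $w^b$ evaluated at $t=x_3=0$. Let
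$$\Omega=\{(y,z):\varrho>0\},\qquad\varrho=1-(|\operatorname{Im}y|+|\arg z|)/\sigma.$$
Choose $\sigma$ small, independently of $\eta$, so that $W_*(\Omega)$ lies in a fixed compact subset of $\mathcal V_{\mathbb C}$.

For an integer $m\ge1$ and $\lambda\in\Sigma_m=\{\operatorname{Re}\lambda+|\operatorname{Im}\lambda|\le m\}$, put
$$n=2m-\operatorname{Re}\lambda,\qquad\Theta_{m,\lambda}=e^{\lambda\tau+(2m-\lambda)\Lambda z}.$$
Then $m,|\operatorname{Re}\lambda|,|\operatorname{Im}\lambda|\le n$. On $\partial\Sigma_m$ we also have $|\lambda|\ge n/3$ and $|\arg\lambda|\le3\pi/4$.

An *atom* is a function $\Theta_{m,\lambda}\phi(y,z)$, where $\phi$ is holomorphic on $\Omega$ with values in a Banach space. On a ray $z=re^{i\theta}$ with $y$ fixed, we use two norms:
$$|\phi|_{\rm ray}=\sup_{r>0}|\phi|,\qquad\|\phi\|_{\rm ray}=\sum_{j\ge0}\ \sup_{j\ell<r\le(j+1)\ell}|\phi|.$$
For $k\in\{0,\frac12,1\}$, the two corresponding *costs* of the atom are
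$$e^{8m}n^k\sup_{y,\theta}\varrho^m|\phi|_{\rm ray},\qquad e^{8m}n^k\sup_{y,\theta}\varrho^m\|\phi\|_{\rm ray}.$$

Let $f$ be a function on the real domain $D=\{y\in\mathbb R^2,\ 0<\Lambda z<\tau<4\}$. Define $|f|_k$ and $\|f\|_k$ as the infimum of the respective total costs, over all representations of $f$ as an integral of a measurable family of atoms. For functions on the wall, define $|\cdot|_k$ in the same way, with atoms $e^{\lambda\tau}\phi(y)$ and $\theta=0$.

On $D$ we have
$$|\Theta_{m,\lambda}|\le e^{8m-n(\tau-\Lambda z)}. \tag{3.1}$$
So these are norms that dominate the supremum norm. They are complete, since representations can be concatenated. They have four further properties.

**(P1) Products.** The indices $m,\lambda,n$ add under multiplication, and $n+n'\le2nn'$. Hence
$$|f|_k\le\|f\|_k,\qquad|fg|_k\le2|f|_k|g|_k,\qquad\|fg\|_k\le2|f|_k\|g\|_k.$$
Bounded holomorphic functions on $\Omega$ are multipliers. The formulas
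$$1=\Theta_{1,0}e^{-2\Lambda z},\qquad \tau-\Lambda z=\frac1{2\pi i}\oint_{|\lambda|=1/2}\Theta_{1,\lambda}e^{-2\Lambda z}\frac{d\lambda}{\lambda^2}$$
give
$$|1|_1+|\tau|_1+|\Lambda z|_1+\|e^{-z/\ell}\|_1+\|(z/\ell)e^{-z/\ell}\|_1\le C,\qquad\|1\|_1\le C/\delta.$$
Taylor series now give two composition rules.

- If $\varphi(t,x_3;y,z)$ is bounded and holomorphic on $\{|t|,|x_3|<r_1\}\times\Omega$, then $|\varphi|_1\le C$ and $|\varphi-\varphi(0,0;\cdot)|_1\le C\eta$.
- If $\Phi$ is bounded and holomorphic on a fixed neighbourhood of the range of $W_*$, then $|\Phi(W)-\Phi(W_*)|_1\le C|W-W_*|_1$ whenever the right side is small.

**(P2) Derivatives.** Let $Z$ be one of $\partial_\tau,\nabla_y,z\partial_z$. Then
$$\|Zf\|_0\le C\|f\|_1,\qquad\Big|z^{-1}\int_0^zf\Big|_0\le|f|_0.$$
For the first bound, $\partial_\tau$ multiplies an atom by $\lambda$. For the other derivatives, write $\Theta_{m,\lambda}=\Theta_{m+1,\lambda}e^{-2\Lambda z}$ and apply Cauchy's estimate in $(y,\log z)$ with radius $c\varrho/(m+1)$. The extra factor $(2m-\lambda)\Lambda ze^{-2\Lambda z}$ is $O(n)$. The second bound holds because $|\Theta_{m,\lambda}|$ increases along rays.

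**(P3) Sweeping.** Every atom is an average of atoms with $\lambda\in\partial\Sigma_m$, at no greater cost. Indeed, at each point of $D$, the function $\lambda\mapsto\Theta_{m,\lambda}$ is bounded and holomorphic on $\Sigma_m$. It therefore equals its average over harmonic measure. The function $n$ is positive and harmonic, so its average is at most $n$. Jensen's inequality gives the same for $n^k$.

**(P4) Pointwise bounds.** On $D'=\{2\le\tau<4,\ 0<\Lambda z\le1\}$,
$$|Z^\beta f|\le C_\beta\frac{\ell}{\ell+z}\|f\|_0.$$
To see this, use Cauchy's estimates and the mean value property on discs of radius $cz/m$, with $\int|\phi|\,dr\le\ell\|\phi\|_{\rm ray}$. The resulting powers of $n$ are absorbed by the factor $e^{-n}$ in (3.1).

Call an atom *high* if $\delta\sqrt n>\eta$. For an integral of high atoms, the same bound, with the total cost in place of $\|f\|_0$, gains the factor $e^{-\eta^3/2\varepsilon}$. The same gain holds on the wall.

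## 4. An exponentially accurate solution near the wall

Let $G^E=-\varepsilon L_{W^E}^{-1}(\partial_t+v\cdot\nabla_x)M(W^E)$. We look for
$$F=M(W^0+U)+G^E+G. \tag{4.1}$$
A superscript $\flat$ denotes the trace at $z=0$. Let $\mathcal U$ be the space of pairs $\mathsf u=(U,G)$, where $U=(U_w,U_p,U_q)$ and $G$ is $X$-valued, such that
$$U_p^\flat=U_q^\flat=0,\qquad\int v_3G\,dv=0.$$
Its norm is
$$\begin{aligned}\|\mathsf u\|_{\mathcal U}={}&\|(U,G)\|_1+\|\partial_z(U_p,U_q)\|_0+\delta\|(\partial_zU,v_3\partial_zG)\|_{1/2}\\&+\delta^{-1}\|G\|_{1/2}+|U^\flat|_1+\delta^{-1}|(\alpha U_w^\flat,G^\flat)|_{1/2},\end{aligned}$$
where $v_3\partial_zG$ is measured in $Y$.

The source space $\mathcal S$ consists of pairs $(S,b)$ with $S=s+\delta^2f$, where $s,f,b$ take values in $Y^0,Y,X^b$ respectively. Its norm is
$$\inf_{S=s+\delta^2f}\big(\delta^{-1}\|s\|_{1/2}+\|f\|_0\big)+\delta^{-1}|b|_{1/2}.$$
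Using a fixed projection onto $Y^0$, we see that
$$\|(S,0)\|_{\mathcal S}\le C\big(\delta^{-1}\|S\|_{1/2}+\delta^{-2}\|\mathsf mS\|_0\big). \tag{4.2}$$
The model operator is
$$\mathcal L\mathsf u=\Big(\delta^2(\partial_\tau+v_3\partial_z)(M'(W_*)U+G)+L_{W_*}G,\ \ \mathcal B_{w_*^\flat}(M'(W_*)U+G)^\flat\Big).$$

**Proposition 3.** For every $\mathsf s\in\mathcal S$ there is $\mathsf u\in\mathcal U$ with $\mathcal L\mathsf u=\mathsf s+\mathcal E+\mathcal H$, where
$$\|\mathsf u\|_{\mathcal U}\le C\|\mathsf s\|_{\mathcal S},\qquad\|\mathcal E\|_{\mathcal S}\le C\sqrt\eta\,\|\mathsf s\|_{\mathcal S},$$
and $\mathcal H$ is an integral of high atoms of total $\mathcal S$-cost at most $2\|\mathsf s\|_{\mathcal S}$.

*Proof.* **Step 0: reduction to one atom.** Sweep a representation of $\mathsf s$ by (P3), and put the high atoms into $-\mathcal H$. It remains to treat a source $e^{\lambda\tau}(s+\delta^2f,b)$ with $\lambda\in\partial\Sigma_m$ and $\delta\sqrt n\le\eta$. The construction below is linear, continuous in $\lambda$, and preserves holomorphy in $(y,z)$. So it can be integrated over the atoms.

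We estimate ray by ray. In this proof, $\|\cdot\|$ means $\|e^{-(2m-\lambda)\Lambda z}\,\cdot\,\|_{\rm ray}$. Put $\varkappa=\delta/\sqrt n$ and normalize
$$\|f\|+\varkappa^{-1}(\|s\|+\|b\|_X)\le1.$$
We will use
$$\delta^2\le\eta\varkappa,\qquad n\varkappa\le\eta,\qquad\varkappa/\ell\le\sqrt\eta. \tag{4.3}$$
Along a ray, the weight in $\|\cdot\|$ decays at a rate between $\Lambda n/2$ and $2\Lambda n\le2\sqrt\eta/\varkappa$.

Let $\pi_V=(\mathsf mM'(V))^{-1}\mathsf m:Y\to\mathbb C^5$. The pairings in §2 give
$$\pi_V(v_3\,g\cdot\mathsf a)=\Big(d_1g_1,\ d_2g_2,\ \tfrac53d_3g_3,\ \tfrac{5p}{3T}d_3g_3,\ 0\Big), \tag{4.4}$$
with $d_i(V)>0$ for real $V$. We may assume $|\arg d_i|\le1/10$ on $\mathcal V_{\mathbb C}$. Write $\pi_{W_*}f=(f_1,\dots,f_5)$ and
$$\tilde f=\big(f_1,\ f_2,\ f_3-\tfrac{2T_*}{5p_*}f_4\big).$$

**Step 1: frozen coefficients.** Fix $V\in\mathcal V_{\mathbb C}$. A prime denotes $\partial_z$ at fixed $V$. Write $\Pi's=v_3\,\varsigma\cdot\mathsf e$, and take $w^\circ,g^\circ,h^\circ,h_i$ from Lemma 2 with $\xi=z/\delta^2$. Then $\varsigma,w^\circ,g^\circ,h^\circ$ are $O(\varkappa)$.

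For $i\le3$ we solve
$$\delta^2\hat w_i'+g_i=\varsigma_i,\qquad\lambda\hat w_i+d_ig_i'=\tilde f_i,\qquad(\hat w_i,g_i)(0)=(w_i^\circ,g_i^\circ)+c_i(1,-\alpha\gamma_i),$$
where $c_i$ is an unknown constant. Let $\omega=\sqrt{\lambda/d_i}$. The combinations $g_\pm=g_i\pm\delta\omega\hat w_i$ satisfy
$$g_\pm'\pm(\omega/\delta)g_\pm=\tilde f_i/d_i\pm(\omega/\delta)\varsigma_i.$$
The right side is $O(1)$, and $\operatorname{Re}(e^{i\theta}\omega/\delta)\ge c/\varkappa$. Integrating from infinity gives $\|g_-\|\le C\varkappa$. The boundary condition becomes
$$(\alpha\gamma_i+\delta\omega)c_i=g_i^\circ-\delta\omega w_i^\circ-g_-(0).$$
Both $\gamma_i$ and $\omega$ lie in a fixed closed subsector of the right half-plane. Therefore
$$(\alpha+\delta\sqrt n)|c_i|\le C\varkappa.$$
This bound is the source of the uniformity in $\alpha$. It gives $|g_+(0)|\le C\varkappa$, and integrating from $0$ gives $\|g_+\|\le C\varkappa$.

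Put $G=g\cdot\mathsf a+h^\circ+\sum c_ih_i$. Then
$$\begin{gathered}\delta^2v_3(\hat w\cdot\mathsf e+G)'+L_VG=s+\delta^2v_3\,g'\cdot\mathsf a,\\ \mathsf m(v_3G)=\mathsf m(v_3\,g\cdot\mathsf a),\qquad\mathcal B(\hat w\cdot\mathsf e+G)(0)=b.\end{gathered}\tag{4.5}$$
Since $h_i=O(\alpha)$,
$$n\|\hat w\|+\|g'\|+\varkappa^{-1}\big(\|(g,G)\|+\delta^2\|(\hat w',v_3G')\|+\alpha|\hat w(0)|\big)\le C. \tag{4.6}$$
These bounds come from pointwise majorants independent of $V$. By Cauchy's estimate, they also hold for the $V$-derivatives.

**Step 2: variable coefficients and sound waves.** Substitute $V=W_*(y,z)$ in $\hat w,g,g',G$. The bounds (4.6) persist. A full $z$-derivative differs from the frozen one by $\partial_zW_*\cdot\partial_V$, and $|\partial_zW_*|\le C/\ell$.

Define $U=(w,p,q)$ by $p(0)=q(0)=0$ and
$$\partial_zq=\frac{3f_4}{5p_*}-\frac{d_3g_3'}{T_*},\qquad\partial_zp=\frac{p_*}{T_*}(f_5-\lambda q),\qquad w=\hat w-\lambda^{-1}q\,\partial_zw_*.$$
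Because of the weight, integration from $0$ has norm at most $C/(\Lambda n)$. Hence
$$\|\partial_z(p,q)\|\le C,\qquad n\|(p,q)\|\le C\sqrt\eta.$$
Writing $q=z\cdot(q/z)$ and using the decay of $\partial_zw_*$, we also get
$$\|q\partial_zw_*\|+\ell\|\partial_z(q\partial_zw_*)\|\le C.$$
Together with (4.3) and (4.6), these estimates bound every term of the $\mathcal U$-norm. The constraints defining $\mathcal U$ hold, and the boundary equation holds exactly.

**Step 3: the error.** Let $\mathcal E$ be the interior error. By (4.5), each of its terms is either $O(\delta^2)$, or contains a derivative of $W_*$ and is $O(\delta^2/(n\ell))$. So $\|\mathcal E\|\le C\sqrt\eta\,\varkappa$.

The moments need a finer estimate. Since $W_*$ is a steady solution of the one-dimensional Euler system, $\pi_{W_*}(\lambda+v_3\partial_z)(M'(W_*)U)$ is the linearized Euler expression
$$\Big(\lambda w+q\partial_zw_*+(0,0,\tfrac23T_*\partial_zq),\ \ \lambda p+\tfrac53p_*\partial_zq,\ \ \lambda q+\tfrac{T_*}{p_*}\partial_zp\Big).$$
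Add (4.4) with $g'$ in place of $g$. By the definition of $U$, the sum is exactly $(f_1,f_2,f_3,f_4+\lambda p,f_5)$.

The other terms of $\delta^{-2}\pi_{W_*}\mathcal E$ are $\lambda\pi_{W_*}G$ and, by the second identity in (4.5), terms of size $O(\varkappa/\ell)$. Thus
$$\delta^{-2}\|\mathsf m\mathcal E\|\le C(n\|p\|+n\varkappa+\varkappa/\ell)\le C\sqrt\eta.$$
Now apply (4.2). ∎

For $F$ as in (4.1), let $\mathcal N(\mathsf u)=(\mathcal P(F),\mathcal B_{w^b}F^\flat)$. The second component lies in $X^b$, because $\int v_3F^\flat=0$.

**Lemma 4.** We have $\|\mathcal N(0)\|_{\mathcal S}\le C\sqrt\eta\,A$. For small $r$, the map $\mathcal R=\mathcal N-\mathcal N(0)-\mathcal L$ is Lipschitz from the $r$-ball of $\mathcal U$ to $\mathcal S$, with constant $C(\sqrt\eta+r)$.

*Proof.* We use two identities. The normal flux has the form
$$\Phi(W):=\mathsf m(v_3M(W))=p\,\mathbf n+q\Psi(W),$$
with $\mathbf n$ constant and $\Psi$ holomorphic. When $q=0$,
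$$\mathcal B_{w^b}M(W)=\alpha\frac p{\sqrt{2\pi T}}(\mathcal M_w-\mathcal M_{w^b}). \tag{4.7}$$

*The residual at $0$.* The function $\mathcal P(M(W^E)+G^E)$ is $\varepsilon^2$ times a bounded holomorphic function. By (P1), its $\mathcal S$-norm is at most $C\varepsilon^2\delta^{-3}\le C\sqrt{\eta\varepsilon}$. The term $\mathcal B_{w^b}G^E$ contributes $C\varepsilon/\delta=C\sqrt{\eta\varepsilon}$.

By (4.7), $\mathcal B_{w^b}M(W^0)$ vanishes if the wall is matched or $\alpha>\sqrt\varepsilon$. Otherwise it contributes $C\alpha/\delta=C\sqrt\eta\,\alpha/\sqrt\varepsilon$.

Finally, $\Delta_0=M(W^0)-M(W^E)$ is nonzero only when $A\ge1$. It is $e^{-z/\ell}$ times a function of the kind in (P1), so
$$\|\partial_\tau\Delta_0\|_0+\eta\|\nabla_y\Delta_0\|_0+\delta\|\partial_z\Delta_0\|_{1/2}+\delta^{-1}\|Q(\Delta_0,G^E)\|_{1/2}\le C\sqrt\eta.$$
Moreover, $\mathsf m(v_3\partial_z\Delta_0)=\partial_z[q^E(\Psi(W^0)-\Psi(W^E))]$ is $O(\eta)$ in $\|\cdot\|_0$, because $q^E$ contains the factor $x_3=\eta z$. With (4.2), this proves the first claim.

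*The Lipschitz bound in the interior.* Put $r'=\sqrt\eta+r$ and $W=W^0+U=(w,p,q)$. By (P1) and (P2), each of the quantities
$$|W-W_*|_1,\quad|\partial_z(p,q,w^E)|_0,\quad|q/z|_0,\quad\delta|\partial_z(W,W_*)|_{1/2},$$
$$\|z\partial_z(w-w^E-w_*)\|_0,\quad\delta^{-1}|G^E+G|_{1/2}$$
is at most $Cr'$. Also $\|z\partial_zw_*\|_0+|z\partial_zw|_0\le C$.

Let $(\dot U,\dot G)$ be a unit vector of $\mathcal U$. Put $\dot F=M'(W)\dot U+\dot G$ and $\Delta=(M'(W)-M'(W_*))\dot U$. The interior part of the derivative of $\mathcal R$ in this direction is
$$\delta^2\big[\partial_\tau\Delta+\eta\bar v\cdot\nabla_y\dot F\big]+\big[(L_W-L_{W_*})\dot G-2Q(\dot F,G^E+G)\big]+\delta^2v_3\partial_z\Delta.$$
The first bracket is $O(r')$ in $\|\cdot\|_0$. The second is $Y^0$-valued and $O(\delta r')$ in $\|\cdot\|_{1/2}$. Also $\delta\|\partial_z\Delta\|_{1/2}\le Cr'$.

By (4.2), it remains to show $\|\mathsf m(v_3\partial_z\Delta)\|_0\le Cr'$. This moment is the difference between the linearizations at $W$ and at $W_*$ of
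$$\partial_z\Phi(W)=\Phi_p(W)\partial_zp+\Phi_q(W)\partial_zq+q\Psi_w(W)\partial_zw.$$
The first two terms contribute $O(r')$ by the bounds listed above. With $\dot U=(\dot w,\dot p,\dot q)$, the third contributes
$$\begin{aligned}&\frac qz\Big[\Psi_{wW}(W)\dot U\,z\partial_zw+\Psi_w(W)\,z\partial_z\dot w\Big]+\dot q\,\Psi_w(W)\partial_zw^E\\&\quad+\frac{\dot q}z\Big[\Psi_w(W)\,z\partial_z(w-w^E-w_*)+(\Psi_w(W)-\Psi_w(W_*))\,z\partial_zw_*\Big].\end{aligned}$$
Each of these products is $O(r')$ in $\|\cdot\|_0$ by (P1).

*The Lipschitz bound at the wall.* By (4.7), the wall part of the derivative is
$$[J(W^\flat,w^b)-J(W_*^\flat,w_*^\flat)]\,\alpha\dot w^\flat+(\mathcal B_{w^b}-\mathcal B_{w_*^\flat})\dot G^\flat,$$
with $J$ holomorphic. If $\alpha>\sqrt\varepsilon$, then $|w^b-w_*^\flat|_1\le C\eta$, and both terms are $O(\delta r')$ in $|\cdot|_{1/2}$. Otherwise both are $O(\alpha)$, and $\alpha\le\delta\sqrt\eta$. ∎

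We now iterate. Start from $\mathsf u_0=0$ and $\mathsf s_0=\mathcal N(0)$. Given $\mathsf s_j$, Proposition 3 provides $\mathsf v_j$ with $\mathcal L\mathsf v_j=-\mathsf s_j+\mathcal E_j+\mathcal H_j$. The spaces are invariant under complex conjugation, so we may take real parts. Put
$$\mathsf u_{j+1}=\mathsf u_j+\mathsf v_j,\qquad\mathsf s_{j+1}=\mathcal E_j+\mathcal R(\mathsf u_{j+1})-\mathcal R(\mathsf u_j).$$
Then $\mathcal N(\mathsf u_j)=\mathsf s_j+\sum_{i<j}\mathcal H_i$.

Fix $\eta$ small. By induction, $\|\mathsf s_{j+1}\|_{\mathcal S}\le\frac12\|\mathsf s_j\|_{\mathcal S}$ and $\|\mathsf u_j\|_{\mathcal U}\le C\sqrt\eta A$. The limit $\mathsf u$ satisfies $\mathcal N(\mathsf u)=\sum\mathcal H_i$, which is an integral of high atoms of bounded cost.

Call $F$ *near-Maxwellian* if $F=M(W)+G$ with $W\in\mathcal K$ and $\|G\|_X\le C\sqrt\varepsilon$. Put $t_0=\eta/2$ and $x_0=\eta^{3/2}/6$. Property (P4) now gives the following.

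**Proposition 5.** On $|t|\le t_0$, $0\le x_3\le6x_0$, there is a near-Maxwellian $F^a=M(W^a)+G^a$ with
$$\|Z^\beta\mathcal P(F^a)\|_Y+\|\mathcal B_{w^b}F^a\|_X\le C_\beta e^{-c/\varepsilon},\qquad\|Z^\beta(F^a-M(W^E))\|_X\le\frac{C_\beta A\sqrt\varepsilon}{\sqrt\varepsilon+x_3}.$$

## 5. Three stability lemmas

Consider a region $(t',t'')\times\mathbb R^2\times I$, where $I$ is an interval whose lower end may be the wall. Its *entry boundary* consists of $\{t=t'\}$ and the faces other than the wall. Suppose that
$$\varepsilon(\partial_t+v\cdot\nabla_x)|R|+\tilde\nu|R|\le S,\qquad \tilde\nu>0,$$
and that at the wall $|R|$ is at most $|b|$ plus the Maxwell reflection of $|R|$. Then
$$\sup\|R\|_X\le C\Big(\sup_{\rm entry}\|R\|_X+\sup\|b\|_X+\sup\|S/\tilde\nu\|_X\Big). \tag{5.1}$$
To see this, integrate along backward characteristics. Treat first $v_3<0$, where they never meet the wall, and then $v_3>0$.

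**Lemma 6.** There are $\Gamma,c_1>0$ such that the following holds for small $\varepsilon$. Let $F$ be near-Maxwellian, and let $\omega=e^{(\phi(x_3)-\Gamma t)/\varepsilon}$ with $\phi$ bounded and $|\phi'|\le c_1$. The problem
$$\varepsilon(\partial_t+v\cdot\nabla_x)R-2Q(F,R)=S,\qquad\mathcal B_{w^b}R=b, \tag{5.2}$$
with given incoming values on the entry boundary, is uniquely solvable, and
$$\sup\omega\|R\|_X\le C\Big(\sup_{\rm entry}\omega\|R\|_X+\sup\omega\|b\|_X+\sup\omega\|S\|_Y\Big).$$

*Proof.* Apply (5.1) to $\omega R$ with $\tilde\nu=\nu+\Gamma$. After division by $\tilde\nu$, the operator $K+2Q(G,\cdot)+v_3\phi'$ has norm at most $C(\Gamma^{-1}+\sqrt\varepsilon+c_1)$ on $X$. A Neumann series concludes. ∎

**Lemma 7.** Let $F$ be near-Maxwellian, with $\mathcal P(F)=S$ and $\mathcal B_{w^b}F=b$. At distance $d$ from the entry boundary, its negative part satisfies
$$\|F_-\|_X\le C(\sup\|S\|_Y+\sup\|b\|_X)+Ce^{-cd/\varepsilon}\sup_{\rm entry}\|F_-\|_X.$$

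*Proof.* The inequality $F<0$ forces $|v|\ge r_\varepsilon$, where $r_\varepsilon\to\infty$. The collision frequency of $F$ is at least $c\langle v\rangle$. Thus, with $Q^+$ the gain term,
$$\varepsilon(\partial_t+v\cdot\nabla_x)F_-+c\langle v\rangle F_-\le2\cdot1_{|v|\ge r_\varepsilon}Q^+(M+|G|,F_-)+|S|.$$
By (2.1), the gain term here is $o(1)\|F_-\|_X$ in $Y$. The mass flux into the wall is positive, so $F_-(v)\le F_-(\bar v,-v_3)+|b|$ there. Multiply by $\exp(c'\min(\operatorname{dist}-d,0)/\varepsilon)$, with $c'$ small and $\operatorname{dist}$ the distance to the entry boundary, and apply (5.1). ∎

The last lemma is a variant of the estimate of [GJJ] that needs no bound on the temperature ratio.

**Lemma 8.** On $[0,t_1]\times\mathbb R^3$, let $F=M(W)+\varepsilon G$ with $W\in\mathcal K$, $|\nabla_{t,x}W|\le C$ and $|G|\le CM(W)^{3/4}$. There is $N_0$, depending only on $\mathcal K$ and $a$, such that for small $\varepsilon$ the whole-space solution of (5.2) satisfies
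$$\sup\|R\|_X\le C\varepsilon^{-N_0}\mathsf d,\qquad\mathsf d:=\sup\|R(0)\|_X+\sup\|S\|_Y.$$

*Proof.* Let $\varpi=\min(M^{-1/2},\varepsilon^{-j}e^{a|v|^2/2})$, with $j$ to be chosen, and put $f=\varpi R$. In this proof we use the flat $L^2_v$ product. Split $f=f^0+f^\perp$, with $f^0$ in the kernel of the symmetric operator $M^{-1/2}LM^{1/2}$.

We have $\varpi=M^{-1/2}$ for $|v|^2\le r^2:=cj|\log\varepsilon|$. For $|v|^2\ge Cj|\log\varepsilon|$, $\varpi$ is independent of $(t,x)$. Therefore
$$|(\partial_t+v\cdot\nabla_x)\log\varpi|\le C\min(\langle v\rangle^3,\ j|\log\varepsilon|\langle v\rangle).$$
The minimum of two weights satisfying (2.1) also satisfies it. So the kernel of $\Xi=\varpi L\varpi^{-1}-M^{-1/2}LM^{1/2}$ is bounded by $2\mathsf k(v-v')$, and it vanishes when $|v|,|v'|\le r$. Since $f^0$ has Gaussian decay,
$$|(\Xi f,f)|\le Cr^{-1/2}\|\nu^{1/2}f^\perp\|^2+Ce^{-cr^2}\|f\|^2.$$
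Choose $j$ so that $e^{-cr^2}\le\varepsilon$. Applying (2.1) at temperature $4T/3$ gives $|(\varpi Q(G,R),f)|\le C\|\nu^{1/2}f\|^2$.

Now use the energy identity with spatial weight $e^{-|x-x'|}$. The dissipation $c\varepsilon^{-1}\|\nu^{1/2}f^\perp\|^2$ absorbs all the $f^\perp$ terms. Gronwall's lemma gives
$$\sup_{t,x'}\|R(t)\|_{L^2(B(x',1)\times\mathbb R^3)}\le C\varepsilon^{-j-1}\mathsf d. \tag{5.3}$$

Next, $h=e^{a|v|^2}|R|$ satisfies $h\le C(\mathsf d+\varepsilon\sup h)+\mathcal Ih$, where
$$\mathcal Ih=\frac1\varepsilon\int_0^te^{-c\langle v\rangle s/\varepsilon}\int\mathsf k(v-v')\,h(t-s,x-sv,v')\,dv'ds.$$
Iterate this once, with inner variables $(s',v'')$. In $\mathcal I^2h$, discard the set where $|v|>R_0$, or where one of $|v-v'|$, $|v'-v''|$, $s'/\varepsilon$ lies outside $[1/R_0,R_0]$. For large $R_0$, this set contributes at most $\frac12\sup h$.

On the remaining set the kernels are bounded, and the map $v'\mapsto x-sv-s'v'$ has Jacobian at least $(\varepsilon/R_0)^3$. By Cauchy–Schwarz and (5.3), this part is at most $C\varepsilon^{-j-5/2}\mathsf d$. Take $N_0=j+3$. ∎

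## 6. Proof of part (a)

Fix an integer $N\ge2N_0+2$.

**The interior expansion.** Extend $W^E(0)$ from $x_3\ge x_0/2$ to a function $\widetilde W\in C_b^\infty(\mathbb R^3)$ with values in the range of $W^E(0)$. Let $\chi(x_3)$ be a cutoff equal to $1$ on $[x_0,5x_0]$ and supported in $(x_0/2,6x_0)$. Define a whole-space Euler datum by its moments
$$\chi\,\mathsf mF^a(0)+(1-\chi)\,\mathsf mM(\widetilde W).$$
By Proposition 5, it differs from $\widetilde W$ by $O(A\sqrt\varepsilon)$ in every $C_b^k$.

By the theory of symmetric hyperbolic systems in uniformly local spaces [Ka], the Euler solutions $W^H$ with these data exist on a common interval $[-t_1,t_1]$. They are bounded in $C_b^\infty$ and take values in $\mathcal K$. After shrinking $t_1$, energy estimates on backward cones give
$$W^H-W^E=O(A\sqrt\varepsilon)\qquad\text{for }x_3\ge2x_0,\ 0\le t\le t_1. \tag{6.1}$$

Let $F^H=\sum_{j=0}^{N+1}\varepsilon^jF_j$ be the usual Hilbert expansion [Ca], with $F_0=M(W^H)$. Thus
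$$L_{W^H}F_{j+1}=-(\partial_t+v\cdot\nabla_x)F_j+\sum_{i=1}^jQ(F_i,F_{j+1-i}),$$
and for $j\ge1$ the moments $\mathsf mF_j$ solve inhomogeneous linearized Euler systems with zero initial data. By the bounds on $L^{-1}$ in §2, each derivative of $F_j$ is $O(M(W^H)^{3/4})$. Each derivative of $\mathcal P(F^H)$ is $O(\varepsilon^{N+1})$ in $Y$.

**Matching.** We claim that $R=F^a-F^H$ is $O(\varepsilon^N)$ at $t=0$, for $x_0<x_3<5x_0$. There $\mathsf mR=0$ and $F^a+F^H=2M(W^E)+O(\sqrt\varepsilon)$. So for every $f\in X$,
$$\|f\|_X\le C\big(\|Q(F^a+F^H,f)\|_Y+|\mathsf mf|\big). \tag{6.2}$$
Moreover, the following hold together with all derivatives:
$$Q(F^a+F^H,R)=\varepsilon(\partial_t+v\cdot\nabla_x)R+O(\varepsilon^{N+1}),\qquad\partial_t\mathsf mR=-\nabla_x\cdot\mathsf m(vR)+O(\varepsilon^N).$$

Suppose that all derivatives of $R$ at $t=0$ are $O(\varepsilon^j)$ for some $j<N$. This is true for $j=0$. By the first identity, all derivatives of $Q(F^a+F^H,R)$ are then $O(\varepsilon^{j+1})$.

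We show that $\partial_t^i\partial_x^\beta R=O(\varepsilon^{j+1})$ by lexicographic induction on $(i,|\beta|)$. The moments of this derivative vanish if $i=0$. If $i\ge1$, they are $O(\varepsilon^{j+1})$ by the second identity. Leibniz's rule and (6.2) complete the step. The claim follows by induction on $j$.

**An exact interior solution.** Both $F^a$ and $F^H$ are defined for negative times. Lemma 7 therefore gives
$$\|F^a(0)_-\|_X\le Ce^{-c/\varepsilon}\quad(x_3\le5x_0),\qquad\|F^H(0)_-\|_X\le C\varepsilon^N.$$
Let $\chi_1$ be a cutoff equal to $1$ on $[2x_0,4x_0]$ and supported in $(x_0,5x_0)$. Put
$$F^i(0)=\big(\chi_1F^a(0)+(1-\chi_1)F^H(0)\big)_+=F^H(0)+O(\varepsilon^N).$$
Since $N>2N_0$, Lemma 8 and the contraction principle give a whole-space solution $F^i=F^H+O(\varepsilon^{N-N_0})$ of $\mathcal P(F^i)=0$ on $[0,t_1]$ with this datum. By (6.1),
$$F^i=M(W^E)+O(A\sqrt\varepsilon)\qquad\text{for }x_3\ge2x_0. \tag{6.3}$$

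**Gluing.** On $2x_0<x_3<4x_0$, the difference $F^a-F^i$ solves (5.2) with background $(F^a+F^i)/2$. Its source and initial value are $O(e^{-c/\varepsilon})$, and it is bounded on the faces. Apply Lemma 6 with $\phi$ a small multiple of the distance to the faces. For some $c_2\in(0,c)$, this gives
$$\|F^a-F^i\|_X\le Ce^{(\Gamma t-c_2)/\varepsilon}\qquad\text{for }\tfrac52x_0\le x_3\le\tfrac72x_0.$$
Let $\chi_2$ decrease from $1$ to $0$ across this interval. Then $\widetilde F=\chi_2F^a+(1-\chi_2)F^i$ is near-Maxwellian on the half-space, and
$$\mathcal P(\widetilde F)=\chi_2\mathcal P(F^a)+\varepsilon v_3\chi_2'(F^a-F^i)+\chi_2(1-\chi_2)Q(F^a-F^i,F^a-F^i).$$
Hence $\mathcal P(\widetilde F)$, $\mathcal B_{w^b}\widetilde F$ and $\widetilde F(0)_-$ are all $O(e^{(\Gamma t-c_2)/\varepsilon})$.

Finally, seek a solution $F=\widetilde F+R$ of (1.1) with $R(0)=\widetilde F(0)_-$. Use the norm $\|R\|=\sup_{t\le\bar t,\,x}e^{-\Gamma t/\varepsilon}\|R\|_X$. By Lemma 6, the associated fixed-point map is bounded by
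$$Ce^{-c_2/\varepsilon}+Ce^{\Gamma\bar t/\varepsilon}\|R\|^2,$$
with the corresponding Lipschitz estimate. Take $\bar t=\min(t_0,t_1,c_2/2\Gamma)$. The map is then a contraction on a ball of radius $2Ce^{-c_2/\varepsilon}$.

We obtain an exact solution $F=\widetilde F+O(e^{-c_2/2\varepsilon})$. Since $F(0)\ge0$, Lemma 7 gives $F\ge0$. Estimate (1.2) follows from Proposition 5 and (6.3). ∎

## 7. Proof of part (b)

Near the wall $F-F^a$ is exponentially small, so it suffices to study $F^a$. Put $\zeta=x_3/\sqrt\varepsilon$. By (P4) and the bound in $\mathcal U$, the functions
$$w^a,\qquad\partial_\zeta w^a,\qquad\partial_{x_3}(p^a,q^a),\qquad G^a/\sqrt\varepsilon$$
are bounded, together with all their $\partial_t$, $\nabla_y$ and $\zeta\partial_\zeta$ derivatives. At the wall, $(p^a,q^a)=(P,0)$.

So along a subsequence, $(w^a,p^a,q^a/\sqrt\varepsilon)\to(w,P,\mathsf q)$, locally uniformly for $\zeta\ge0$ and smoothly for $\zeta>0$. Write $w=(\bar u,T)$. Proposition 5 gives the limit of $w$ as $\zeta\to\infty$.

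For $\zeta>0$, the equation gives $L(G^a/\sqrt\varepsilon)=-v_3\,\partial_\zeta w\cdot\mathsf e+o(1)$, with $L$ taken at $(w,P,0)$. Since $\int v_3G^a=0$, it follows that
$$G^a/\sqrt\varepsilon=-\partial_\zeta w\cdot\mathsf a+o(1)\quad\text{modulo }\operatorname{span}(\mathsf e_1,\dots,\mathsf e_4).$$
These four functions are even in $v_3$. With $\mu=Tk_1$ and $\kappa=T^2k_3$, we get
$$\frac1{\sqrt\varepsilon}\int v_3\begin{pmatrix}1\\\bar v\\|v|^2/2\end{pmatrix}F^a\,dv\ \longrightarrow\ \begin{pmatrix}\rho\mathsf q\\\rho\mathsf q\bar u-\mu\partial_\zeta\bar u\\\rho\mathsf q(\frac52T+\frac12|\bar u|^2)-\kappa\partial_\zeta T-\mu\bar u\cdot\partial_\zeta\bar u\end{pmatrix}.$$
Passing to the limit in the corresponding conservation laws gives (1.3). The same laws bound the $\zeta$-derivatives of the fluxes on the left. So their convergence extends to $\zeta=0$.

For a polynomial $\varphi$ even in $v_3$, the wall condition gives
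$$\int v_3\varphi F^a\,dv=\frac{\alpha P}{\sqrt{2\pi T^a}}\int_{v_3>0}v_3\varphi\,(\mathcal M_{w^b}-\mathcal M_{w^a})\,dv+O(\alpha\sqrt\varepsilon+e^{-c/\varepsilon}).$$
For $\varphi=\bar v-\bar u^a$, the last integral equals $\bar u^b-\bar u^a$. For $\varphi=\frac12|v-u^a|^2$, it equals $2(T^b-T^a)+\frac12|\bar u^b-\bar u^a|^2$. Divide by $\sqrt\varepsilon$ if $\bar\alpha<\infty$, and by $\alpha$ if $\bar\alpha=\infty$. The limit is (1.4). ∎
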